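\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Projections and rectifiability in Heisenberg groups]{The Besicovitch--Federer projection theorem in Heisenberg groups}
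\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the Besicovitch--Federer projection theorem holds for vertical projections in the Heisenberg group $\He^n$. In codimension $k<n$, a set of finite $(2n+2-k)$-dimensional Hausdorff measure is purely unrectifiable if and only if almost all of its vertical projections have measure zero. No density or regularity assumptions are needed.

In the remaining codimension $k=n$, the theorem is false. We construct an Ahlfors--David regular, purely unrectifiable set on which an open set of vertical projections act injectively, and preserve measure up to constants. In $\He^1$, this set is also removable for Lipschitz harmonic functions. So, in the first Heisenberg group, big projections imply neither rectifiability nor non-removability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

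This paper asks whether rectifiability in the Heisenberg group $\He^n$ can be detected by vertical projections, and answers the question in every codimension. We keep the introduction informal. Precise definitions are collected in Section \ref{s:defs}.

The projection theorem of Besicovitch \cite{Be} and Federer \cite{Fe47} says that a Borel set $E\subset\R^d$ with $\calH^m(E)<\infty$ is purely $m$-unrectifiable if and only if almost all of its orthogonal projections to $m$-planes have measure zero. In codimension one, it is the geometric part of the following picture. For a compact set $E\subset\R^d$ with $\calH^{d-1}(E)<\infty$, three properties are equivalent:
\begin{itemize}
\item[(P)] almost every line misses $E$,
\item[(U)] $E$ is purely unrectifiable,
\item[(R)] $E$ is removable for Lipschitz harmonic functions.
\end{itemize}
The equivalence of (U) and (R) rests on the theory of singular integrals, and was completed by David and Mattila \cite{DM} and Nazarov, Tolsa and Volberg \cite{NTV}. The resulting equivalence of (P) and (R) is the harmonic version of Vitushkin's conjecture for sets of finite measure.

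All three properties make sense in $\He^n$. Rectifiable sets of codimension $k\in\{1,\ldots,n\}$ were introduced by Franchi, Serapioni and Serra Cassano \cite{FSSC01,FSSC07}. They have Hausdorff dimension $2n+2-k$, and their building blocks are the \emph{intrinsic Lipschitz graphs}. The corresponding projections are the \emph{vertical projections} $\pi^V$, whose fibres are the left cosets of a $k$-dimensional horizontal subgroup $V$. Removability, defined with the sub-Laplacian, was first studied by Chousionis and Mattila \cite{CM}. Chousionis, F\"assler and Orponen \cite{CFO2} showed that $L^2$ boundedness of the Riesz transform implies non-removability in $\He^1$, and verified this boundedness on intrinsic graphs of compactly supported $C^{1,\alpha}$ functions. Chousionis, Li and Young \cite{CLY} later found intrinsic Lipschitz graphs in $\He^1$ on which it fails.

The relation between (P) and (U) has remained open; see the chapter on Heisenberg groups in Mattila's survey \cite{MaS}. Vertical projections are neither Lipschitz maps nor homomorphisms, and the horizontal lines through a point sweep out only a hypersurface. So the classical proof, which examines a set radially from its own points, does not carry over. Most of the literature on vertical projections concerns their effect on dimension, see for instance \cite{BDFMT,BFMT,FO}. Hovila \cite{Ho} proved a Besicovitch--Federer theorem for the linear projections onto isotropic subspaces of $\R^{2n}$, which applies to \emph{horizontal} projections of low-dimensional sets. The results closest to ours are due to Chousionis, F\"assler and Orponen \cite{CFO1} in $\He^1$, and F\"assler, Orponen and Rigot \cite{FOR} in $\He^n$. They find intrinsic Lipschitz graphs inside regular sets of codimension one with big vertical projections, provided that the sets are already known to be close to vertical planes at most places and scales (the \emph{weak geometric lemma}).

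Our main result is the full projection theorem for $k<n$. In particular, (P) and (U) are equivalent in $\He^n$ for every $n\geq2$. We write $G(k)$ for the family of $k$-dimensional horizontal subgroups, and $|\cdot|$ for Lebesgue measure on the target of $\pi^V$.

\begin{thm}\label{main}
Let $1\leq k<n$, and let $E\subset\He^n$ be a Borel set of $\sigma$-finite $\calH^{2n+2-k}$ measure. If $E$ is purely unrectifiable in codimension $k$, then $|\pi^V(E)|=0$ for almost every $V\in G(k)$. Otherwise, $|\pi^V(E)|>0$ for almost every $V\in G(k)$.
\end{thm}

The restriction $k<n$ cannot be removed:

\begin{thm}\label{mainEx}
Let $n\geq1$. There exists a compact $(n+2)$-Ahlfors--David regular set $E\subset\He^n$ which is purely unrectifiable in codimension $n$, and has the following properties.
\begin{itemize}
\item[(i)] For almost every $V\in G(n)$, we have $|\pi^V(F)|\sim_V\calH^{n+2}(F)$ for all Borel sets $F\subset E$.
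\item[(ii)] For $V$ in a non-empty open subset of $G(n)$, the estimate in \textup{(i)} holds with uniform constants, and $\pi^V$ is injective on $E$.
\end{itemize}
\end{thm}

For $n=1$, Theorem \ref{mainEx} has two further consequences. First, the weak geometric lemma cannot be dropped from the result of \cite{CFO1}, even if big projections are assumed for a whole interval of directions. Thus Orponen's theorem \cite{Or}, that plenty of big projections imply big pieces of Lipschitz graphs, has no analogue in $\He^1$. Second, the injectivity in (ii) is the \emph{flat cone property} of Julia and Nicolussi Golo \cite{JN}. They proved that topological surfaces with this property are locally intrinsic Lipschitz graphs, and left open whether the property implies rectifiability in general. It does not.

The same example shows that (R) does not imply (P) in $\He^1$, even for regular sets with big projections at all scales:

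\begin{thm}\label{mainRem}
For $n=1$, the set $E$ in Theorem \ref{mainEx} can be chosen so that all of its compact subsets are removable for Lipschitz harmonic functions.
\end{thm}

We record two corollaries. The first reduces intrinsic unrectifiability to the classical notion, and the second concerns singular integrals.

\begin{cor}\label{corSlices}
Let $1\leq k<j\leq n$. A Borel set $E\subset\He^n$ with $\calH^{2n+2-k}(E)<\infty$ is purely unrectifiable in codimension $k$ if and only if $E\cap P$ is purely $(j-k)$-unrectifiable, in the Euclidean sense, for almost every horizontal $j$-plane $P$.
\end{cor}

\begin{cor}\label{corRiesz}
Let $\nu\neq0$ be a Radon measure supported on the set of Theorem \ref{mainRem}, with $\nu(B(p,r))\leq Cr^3$ for all balls. Then the Heisenberg Riesz transform is unbounded on $L^2(\nu)$.
\end{cor}

We now describe the proofs. If $k<n$, every horizontal $k$-plane lies in horizontal $(k+1)$-planes. These are isometric to $\R^{k+1}$, and they typically meet $E$ in sets of finite length, to which the classical theorem applies. The idea of reducing a projection theorem to one-dimensional sets by slicing is due to White \cite{Wh} in $\R^d$. Our task is to reassemble the slices without any lower density bound. After blowing up at a typical point, almost every slice looks like a single line, or is empty. Tangent measures are invariant in the directions of these lines, a principle familiar from the theory of Alberti representations (see \cite{DMMPR} for Carnot groups). This confines the lines to a family of parallel vertical planes, but different slices might still select different planes. The key step excludes this by a zero--one law: slices which share a $k$-plane must make the same selection, and the incidence relation between horizontal $k$-planes and $(k+1)$-planes is connected.

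If $k=n$, there are no horizontal $(k+1)$-planes, and the zero--one law fails. A suitably tilted slab in a vertical plane can be moved to a parallel plane without changing the family of transversal horizontal $n$-planes which meet it. For $n=1$, this is the classical conjugacy of lines with respect to a linear line complex. It is also related to Strichartz's observation \cite{St} that functions on $\He^1$ are not determined by their integrals over horizontal lines. We obtain Theorem \ref{mainEx} by moving every second slab, and iterating.

The paper is organised as follows. Section \ref{s:defs} contains the definitions, some integral geometry, and the easy half of Theorem \ref{main}. The other half, and Corollary \ref{corSlices}, are proved in Section \ref{s:main}. In Section \ref{s:example}, we construct the set of Theorem \ref{mainEx}. Section \ref{s:rem} treats removability, and contains the proofs of Theorem \ref{mainRem} and Corollary \ref{corRiesz}.

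\section{Definitions and preliminaries}\label{s:defs}

\subsection{The Heisenberg group and general notation}
The Heisenberg group $\He=\He^n$ is $\R^{2n}\times\R$ with the product
\[
(z,t)\cdot(z',t')=(z+z',t+t'+\tfrac12\omega(z,z')),\qquad \omega(z,z')=\langle x,y'\rangle-\langle y,x'\rangle,
\]
where $z=(x,y)\in\R^n\times\R^n\cong\C^n$. We use the Kor\'anyi metric $d(p,q)=\|q^{-1}p\|$, where $\|(z,t)\|=(|z|^4+16t^2)^{1/4}$, and the dilations $\delta_r(z,t)=(rz,r^2t)$. A vector $v\in\R^{2n}$ is identified with $(v,0)\in\He$. The first component of $p\in\He$ is denoted by $z(p)$; the map $p\mapsto z(p)$ is a $1$-Lipschitz homomorphism. The \emph{horizontal gradient} is defined by
\[
\langle\nabla_\He f(p),v\rangle=\tfrac{d}{ds}f(p\cdot sv)\big|_{s=0},\qquad v\in\R^{2n}.
\]
The unitary group $U(n)$ acts on $\He$ by the isometric automorphisms $(z,t)\mapsto(Oz,t)$. Together with the left translations, it generates a group of isometries $\calG=\He\rtimes U(n)$.

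\subsubsection{Notation}
Throughout, $1\leq k\leq n$ and
\[
m:=2n+2-k.
\]
Balls $B(p,r)$ are closed. Balls and Hausdorff measures in $\He$ refer to the metric $d$. A closed set $E$ is \emph{$m$-Ahlfors--David regular} if $\calH^m(E\cap B(p,r))$ is comparable to $r^m$ for $p\in E$ and $0<r\leq\diam E$. The constants implicit in $\lesssim$ and $\sim$ may depend on $n$, and on the parameters shown as subscripts. The blow-ups of a set $E$ and a measure $\mu$ are
\[
E_{p,r}:=\delta_{1/r}(p^{-1}E)\quad\text{and}\quad \mu_{p,r}(F):=r^{-m}\mu(p\,\delta_r(F)).
\]
Convergence of measures means weak convergence, tested on compactly supported continuous functions.

\subsection{Horizontal planes and vertical projections}
For $1\leq j\leq n$, let $G(j)$ be the set of $j$-dimensional subspaces $V\subset\R^{2n}$ which are \emph{isotropic}, meaning that $\omega$ vanishes on $V\times V$. These are the horizontal subgroups of $\He$. The group $U(n)$ acts transitively on $G(j)$, and we equip $G(j)$ with its invariant probability measure $\gamma_j$.

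For $V\in G(j)$, write $\W_V:=V^\perp\times\R$. Every $p\in\He$ factors uniquely as $p=wv$ with $w\in\W_V$ and $v\in V$. The \emph{vertical projection along $V$} is $\pi^V(p):=w$. Its fibres $wV$ are called \emph{horizontal $j$-planes}, and $V$ is their \emph{direction}. Each of them is isometric to $\R^j$. The space $\calA(j)$ of all horizontal $j$-planes carries the measure
\[
\eta_j(\mathcal S):=\int_{G(j)}|\{w\in\W_V:wV\in\mathcal S\}|\,d\gamma_j(V).
\]
For fixed $p$, the map $w\mapsto\pi^V(pw)$ on $\W_V$ has unit Jacobian. It follows that $\eta_j$ is $\calG$-invariant. It is also homogeneous of degree $2n+2-j$ under dilations, and
\begin{equation}\label{ballProj}
|\pi^V(B(p,r))|\sim r^{2n+2-j},\qquad V\in G(j).
\end{equation}

\begin{lemma}\label{l:trans}
Let $T\subset\R^{2n}$ be a subspace of codimension $k$. Then $V\cap T=\{0\}$ for almost every $V\in G(k)$. If $k<n$, then $U\cap T$ is a line for almost every $U\in G(k+1)$.
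\end{lemma}

\begin{proof}
Write $S^\omega$ for the $\omega$-orthogonal complement of a subspace $S$. Suppose that $V$ is isotropic, $\dim V<k$, and $V\cap T=V\cap T^\omega=\{0\}$. For $S\in\{T,T^\omega\}$, we have $V^\omega\not\subset S+V$. Indeed, otherwise $S^\omega\cap V^\omega\subset S^\omega\cap V=\{0\}$, which is impossible since $\dim S^\omega\geq k>\dim V$. So we may enlarge $V$ by a vector in $V^\omega$ which lies in neither $T+V$ nor $T^\omega+V$. By induction, there is $V\in G(k)$ with $V\cap T=\{0\}$.

Now $\{O\in U(n):OV\cap T\neq\{0\}\}$ is the zero set of a non-trivial real analytic function on a connected manifold, so it has measure zero. This is the first claim. It implies that almost every $U\in G(k+1)$ contains a complement of $T$, which gives the second.
\end{proof}

The next lemma and its proof are those of \cite[Lemma 5.3]{CFO2}, where $n=1$.

\begin{lemma}\label{l:slicing}
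If $k\leq j\leq n$, $U\in G(j)$ and $F\subset\He$, then
\[
\int^*_{\W_U}\calH^{j-k}(F\cap wU)\,dw\lesssim\calH^m(F).
\]
\end{lemma}

\begin{proof}
For $l\in\N$, cover $F$ by balls $B_{i,l}$ of radii $r_{i,l}\leq1/l$ with $\sum_ir_{i,l}^m\lesssim\calH^m(F)+1/l$. The integrand is at most a constant times
\[
\liminf_{l\to\infty}\sum_ir_{i,l}^{j-k}\,\mathbf 1_{\pi^U(B_{i,l})}(w).
\]
Apply Fatou's lemma and \eqref{ballProj}.
\end{proof}

Let $k<j\leq n$. Fix an isometry invariant measure $\lambda$ on the affine $k$-planes of $\R^j$. For $P\in\calA(j)$, let $\lambda_P$ be the corresponding measure on $\{L\in\calA(k):L\subset P\}$. Then, for a constant $c>0$,
\begin{equation}\label{flag}
\int_{\calA(j)}\lambda_P\,d\eta_j(P)=c\,\eta_k.
\end{equation}
Indeed, if $V\in G(k)$ lies in $U\in G(j)$, then $(w,u)\mapsto wu$ is a measure preserving bijection $\W_U\times(U\cap V^\perp)\to\W_V$, and \eqref{flag} follows by averaging over $U(n)$.

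\subsection{Intrinsic graphs and rectifiability}

\begin{definition}
A set $S\subset\He$ is an \emph{$\He$-regular surface of codimension $k$} if, near each of its points, it is the zero set of a continuous $\R^k$-valued map $f$ whose horizontal derivative $\nabla_\He f(p)\colon\R^{2n}\to\R^k$ is surjective and continuous in $p$. A set $E$ is \emph{purely unrectifiable in codimension $k$} if $\calH^m(E\cap S)=0$ for all such $S$.
\end{definition}

By the mean value theorem for maps with continuous horizontal derivatives, for fixed $p\in S$ we have
\begin{equation}\label{taylor}
\nabla_\He f(p)\,(z(q')-z(q))=o(d(q,q'))\quad\text{as }q,q'\to p\text{ in }S.
\end{equation}

\begin{definition}
For $V\in G(k)$ and $\alpha>0$, let
\[
C_V(\alpha):=\{wv:w\in\W_V,\ v\in V,\ \|w\|\leq\alpha|v|\}.
\]
A set $\Gamma$ is an \emph{intrinsic Lipschitz graph along $V$} if, for some $\alpha>0$, we have $\Gamma\cap pC_V(\alpha)=\{p\}$ for all $p\in\Gamma$. We do not require that $\pi^V(\Gamma)=\W_V$.
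\end{definition}

Note that if $T\subset\R^{2n}$ is a subspace with $V\cap T=\{0\}$, then for small $\alpha>0$,
\begin{equation}\label{cone}
\dist(z(q),T)\gtrsim_{V,T}\|q\|,\qquad q\in C_V(\alpha).
\end{equation}
We use the following consequence of Vittone's Lusin theorem, area formula and extension theorem \cite[Theorems 1.2, 1.3 and 1.5]{Vi}.

\begin{thm}[Vittone]\label{t:vittone}
Let $\Gamma$ be an intrinsic Lipschitz graph along $V\in G(k)$. Then $\calH^m$ almost all of $\Gamma$ can be covered by countably many $\He$-regular surfaces of codimension $k$. If $\Gamma$ is Borel and $|\pi^V(\Gamma)|=0$, then $\calH^m(\Gamma)=0$.
\end{thm}

This gives the easy half of Theorem \ref{main}, which is also valid for $k=n$.

\begin{lemma}\label{l:easy}
If a Borel set $E$ is not purely unrectifiable in codimension $k$, then $|\pi^V(E)|>0$ for almost every $V\in G(k)$.
\end{lemma}

\begin{proof}
Choose a surface $S$ and a point $p\in S$ such that $\calH^m(E\cap S\cap B(p,r))>0$ for all $r>0$. Let $T=\ker\nabla_\He f(p)$, where $f$ defines $S$ near $p$. By Lemma \ref{l:trans}, almost every $V$ satisfies $V\cap T=\{0\}$. For such $V$ and small $r$, the set $S\cap B(p,r)$ is an intrinsic Lipschitz graph along $V$, by \eqref{taylor} and \eqref{cone}. Now apply Theorem \ref{t:vittone}.
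\end{proof}

\section{Proof of the main theorem}\label{s:main}

In this section, $k<n$. The letter $L$ denotes an element of $\calA(k)$, the letter $P$ an element of $\calA(k+1)$, and $U$ the direction of $P$. We normalise $\lambda$ so that the hyperplanes of $\R^{k+1}$ meeting a unit segment have measure one.

Fix a compact set $E\subset\He$ with $\calH^m(E)<\infty$, and define measures on $E$ by
\begin{equation}\label{muDef}
\mu_P:=\int\calH^0|_{E\cap L}\,d\lambda_P(L),\qquad
\mu:=\int\mu_P\,d\eta_{k+1}(P)=c\int\calH^0|_{E\cap L}\,d\eta_k(L).
\end{equation}
The last equality is \eqref{flag}. By Lemma \ref{l:slicing},
\begin{equation}\label{muAC}
\mu\lesssim\calH^m|_E,\quad\text{and}\quad\calH^1(E\cap P)<\infty\text{ for almost every }P.
\end{equation}
The heart of the matter is the following statement.

\begin{proposition}\label{p:tangent}
For $\mu$ almost every $p$, there is a subspace $T\subset\R^{2n}$ of codimension $k$ such that $\mu_{p,r}$ converges, as $r\to0$, to a positive multiple of Lebesgue measure on $T\times\R$.
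\end{proposition}

We first deduce Theorem \ref{main} and Corollary \ref{corSlices}. The passage from flat tangents and positive lower density to rectifiability is due to Mattila, Serapioni and Serra Cassano \cite{MSS}; we include the short argument that we need.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{l:easy}, we may assume that $E$ is purely unrectifiable. It is the union of an $\calH^m$ null set and countably many compact sets of finite measure. The null set has null projections by Lemma \ref{l:slicing}, so we may assume that $E$ is compact with $\calH^m(E)<\infty$.

Let $F_j$ be the set of points $p$ which satisfy the conclusion of Proposition \ref{p:tangent}, and for which $\mu(B(p,r))\geq r^m/j$ for $0<r<1/j$. These sets cover $\mu$ almost all of $E$. Fix $p\in F_j$, with subspace $T$. If $q_i\to p$ in $F_j\setminus\{p\}$ and $r_i=d(p,q_i)$, then every limit point of $\delta_{1/r_i}(p^{-1}q_i)$ has norm one. By the lower mass bound at $q_i$, it also lies in the support $T\times\R$ of $\lim\mu_{p,r}$. Choose $V$ with $V\cap T=\{0\}$ from a fixed countable dense subset of $G(k)$. By \eqref{cone}, there is a rational $\alpha>0$ such that
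\[
F_j\cap B(p,\alpha)\cap pC_V(\alpha)=\{p\}.
\]
Group the points of $F_j$ according to the pair $(V,\alpha)$, and split each group into countably many sets of diameter at most $\alpha$. These sets are intrinsic Lipschitz graphs contained in $E$. By Theorem \ref{t:vittone} they are $\calH^m$ null, and hence $\mu$ null by \eqref{muAC}. So $\mu=0$. By \eqref{muDef}, $\eta_k$ almost every $L$ misses $E$, which is the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corSlices}]
By Lemma \ref{l:slicing}, $\calH^{j-k}(E\cap P)<\infty$ for almost every $P\in\calA(j)$. By the Euclidean projection theorem \cite[Theorem 18.1]{Ma}, such a slice is purely unrectifiable if and only if $\lambda_P$ almost every $k$-plane misses it. The claim follows from \eqref{flag} and Theorem \ref{main}.
\end{proof}

The rest of the section is devoted to Proposition \ref{p:tangent}.

\subsection{Sets of finite length}
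In this subsection, we work in $\R^{k+1}$. For a closed set $F$ of locally finite length, a compactly supported Lipschitz function $\varphi$, and a hyperplane $L$, write
\[
N_F\varphi(L):=\sum_{x\in F\cap L}\varphi(x),\qquad\mu_F:=\int\calH^0|_{F\cap L}\,d\lambda(L).
\]
Thus $\int N_F\varphi\,d\lambda=\int\varphi\,d\mu_F$. We have $\mu_F\lesssim\calH^1|_F$ by \cite[Theorem 7.7]{Ma}, and $\mu_F=\calH^1|_F$ for $C^1$ curves by Crofton's formula.

We write $F_i\to F$ if $N_{F_i}\varphi\to N_F\varphi$ in $L^1(\lambda)$ for every such $\varphi$. This implies that $\mu_{F_i}\to\mu_F$, but it is stronger, and the difference will be essential. To quantify it, let
\[
D(F,F'):=\sum_{R=1}^\infty2^{-R}\min\Big\{1,\ \sup_\varphi\|N_F\varphi-N_{F'}\varphi\|_{L^1(\lambda)}\Big\},
\]
where the supremum runs over the $1$-Lipschitz functions vanishing outside $B(0,R)$. Let $\tau,\tau_i$ be lines through the origin. We record two observations:
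\begin{gather}
x_i\to x,\quad\tau_i\to\tau,\quad D(F_i-x_i,\tau_i)\to0\quad\Longrightarrow\quad F_i\to x+\tau,\label{D1}\\
R\in\N,\quad D(F-x,\tau)<2^{-2R-1}\quad\Longrightarrow\quad\mu_F(B(x,2R))\lesssim R.\label{D2}
\end{gather}
For \eqref{D1}, test with $\varphi(x_i+\cdot)$, and note that $x_i+\tau_i\to x+\tau$ by bounded convergence. For \eqref{D2}, test with $\min\{1,(2R+1-|\cdot|)_+\}$.

\begin{lemma}\label{l:euclid}
Let $F\subset\R^{k+1}$ be compact with $\calH^1(F)<\infty$. For $\mu_F$ almost every $x$, there is a line $\tau$ through the origin such that $D((F-x)/r,\tau)\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
By the Euclidean projection theorem, almost every hyperplane misses the purely $1$-unrectifiable part of $F$. So $\mu_F$ is concentrated on countably many compact embedded $C^1$ arcs. Let $\Sigma$ be one of them. By \cite[Theorem 6.2]{Ma}, $\calH^1$ almost every $x\in F\cap\Sigma$ is an interior point of the arc with
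\[
\calH^1((F\triangle\Sigma)\cap B(x,r))=o(r).
\]
For such $x$, we may replace $F$ by $\Sigma$ in the claim.

The curves $\Sigma_r=(\Sigma-x)/r$ converge locally in $C^1$ to a line $\tau$. Hence $N_{\Sigma_r}\varphi(L)\to N_\tau\varphi(L)$ for every $L$ transversal to $\tau$. The $\lambda$-integrals also converge, by Crofton's formula. For $\varphi\geq0$, these two facts give convergence in $L^1(\lambda)$, and the same follows for signed $\varphi$. By the Arzel\`a--Ascoli theorem, the convergence is uniform over each of the families of test functions in the definition of $D$.
\end{proof}

\subsection{Blowing up the slices}
Define a finite measure $\Lambda$ on $\He\times G(k+1)$ by
\[
\int f\,d\Lambda:=\iint f(q,U)\,d\mu_P(q)\,d\eta_{k+1}(P).
\]
Its first marginal is $\mu$. The set $E_{q,r}\cap U$ is the Euclidean blow-up at $q$ of the slice $E\cap qU$. So, by \eqref{muAC} and Lemma \ref{l:euclid}, for $\Lambda$ almost every $(q,U)$ there is a line $\tau(q,U)\subset U$ with
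\begin{equation}\label{tauDef}
\lim_{r\to0}D(E_{q,r}\cap U,\tau(q,U))=0,
\end{equation}
where $D$ is computed in $U$. We identify each line $\tau\in G(1)$ with the orthogonal projection $\R^{2n}\to\tau$. This gives a meaning to $|\tau-\tau'|$, and to $\tau v$ for $v\in\R^{2n}$.

\begin{remark}
There are no difficulties with measurability. For compact $F$, the sets $\{L:\#(F\cap L)\geq N\}$ are $\sigma$-compact. So, off a null set, $L\mapsto\calH^0|_{E\cap L}$ is a Borel family of finite measures. All the functions below are obtained from this family by integration and countable operations. In particular, the suprema in $D$ can be taken over countable families, the quantity in \eqref{tauDef} is lower semicontinuous in $r$, and $\tau(q,U)$ is a limit of normalised second moments of $\mu_{qU}$.
\end{remark}

Disintegrate $\Lambda$ over $\mu$. For $\mu$ almost every $p$, let $\sigma_p$ be the conditional distribution of $\tau(q,U)$ given $q=p$. This is a probability measure on $G(1)$.

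Given $p\in E$ and a sequence $r_i\to0$, we write $E_i:=E_{p,r_i}$. We denote by $\mu^i$, $\mu^i_P$, $\Lambda^i$ and $\tau^i$ the objects above, constructed from $E_i$ in place of $E$. By invariance and homogeneity, $\mu^i=\mu_{p,r_i}$, and $\Lambda^i$ is obtained from $\Lambda$ by the same rescaling in the first variable. Finally, let
\[
e_i(q,U):=D\big((q^{-1}E_i)\cap U,\tau^i(q,U)\big)+\dist(\tau^i(q,U),\spt\sigma_p).
\]

\begin{lemma}\label{l:typical}
For $\mu$ almost every $p$, we have
\begin{equation}\label{density}
0<\limsup_{r\to0}r^{-m}\mu(B(p,r))<\infty,
\end{equation}
and for every sequence $r_i\to0$,
\begin{align}
&\int\varphi(q)\xi(\tau^i(q,U))\,d\Lambda^i-\int\varphi\,d\mu^i\int\xi\,d\sigma_p\to0,&&\varphi\in C_c(\He),\ \xi\in C(G(1)),\label{product}\\
&\int_{B(\0,R)\times G(k+1)}e_i\,d\Lambda^i\to0,&&R\in\N.\label{error}
\end{align}
\end{lemma}

\begin{proof}
We use the density theorems in \cite[2.10.19]{Fe}, which hold in metric spaces. Since $\mu\lesssim\calH^m|_E$ and $\calH^m(E)<\infty$, they give \eqref{density}. They also show that, for a Borel set $F$, we have $\mu(B(p,r)\setminus F)=o(r^m)$ for $\mu$ almost every $p\in F$. Apply this to the preimages of rational intervals under a bounded Borel function $f$. The result is that
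\begin{equation}\label{lebesgue}
\lim_{r\to0}r^{-m}\int_{B(p,r)}|f-f(p)|\,d\mu=0\quad\text{for $\mu$ almost every }p.
\end{equation}
With $f(q)=\int\xi\,d\sigma_q$, this gives \eqref{product} for a countable dense set of functions $\xi$, and then for all $\xi$ by \eqref{density}. The choice $\xi=\dist(\cdot,\spt\sigma_p)$ takes care of the second term of $e_i$ in \eqref{error}.

For the first term, let $f_j(q)$ be the conditional expectation, given $q$, of
\[
\sup_{0<r<1/j}D(E_{q,r}\cap U,\tau(q,U)).
\]
Then $f_j\to0$ almost everywhere, by \eqref{tauDef}. Once $r_i<1/j$, the contribution of the first term to \eqref{error} is at most $r_i^{-m}\int_{B(p,Rr_i)}f_j\,d\mu$. By \eqref{density} and \eqref{lebesgue}, the upper limit of this is $\lesssim_pR^mf_j(p)$. Now let $j\to\infty$.
\end{proof}

We fix a point $p$ as in Lemma \ref{l:typical} for the rest of the section, and write $\sigma=\sigma_p$. We will show that Proposition \ref{p:tangent} holds at $p$.

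\begin{lemma}\label{l:lines}
Every sequence $r_i\to0$ has a subsequence with the following properties.
\begin{itemize}
\item[(a)] For each $R\in\N$, the function $P\mapsto\sup_i\mu^i_P(B(\0,R))$ is $\eta_{k+1}$-integrable.
\item[(b)] For almost every $P$, every subsequence has a further subsequence along which either $E_i\cap P\to\emptyset$, or $E_i\cap P\to\ell$ for a line $\ell\subset P$ with direction $\tau\in\spt\sigma$. In the second case,
\begin{equation}\label{directions}
\int_{B(\0,R)}|\tau^i(q,U)-\tau|\,d\mu^i_P(q)\to0,\qquad R\in\N.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{error} and a diagonal argument, we may assume that the functions
\[
M_R(P):=\sum_i\int_{B(\0,R)}e_i(q,U)\,d\mu^i_P(q),\qquad R\in\N,
\]
are integrable. If $e_i(q,U)<2^{-2R-1}$ for some $q\in P\cap B(\0,R)$, then $\mu_P^i(B(\0,R))\lesssim R$ by \eqref{D2}. Otherwise, $\mu_P^i(B(\0,R))\leq2^{2R+1}M_R(P)$. The planes meeting $B(\0,R)$ have finite measure, so (a) follows.

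For (b), fix $P$ such that all the numbers $M_R(P)$ and $\calH^1(E_i\cap P)$ are finite, and fix a subsequence. If $\mu^i_P(B(\0,R))\to0$ for every $R$, then $E_i\cap P\to\emptyset$. Otherwise, for some $R$, the numbers $\mu^i_P(B(\0,R))$ stay away from zero along a further subsequence. Since $M_R(P)<\infty$, there are then points $q_i\in P\cap B(\0,R)$ with $e_i(q_i,U)\to0$. We may assume that $q_i\to q$ and $\tau^i(q_i,U)\to\tau$. Then $\tau\in\spt\sigma$, and $E_i\cap P$ converges to the line $\ell$ through $q$ with direction $\tau$, by \eqref{D1}.

A sequence of sets cannot converge to two different lines. So the same argument shows that $\tau^i(q_i',U)\to\tau$ for \emph{every} bounded sequence $q_i'\in P$ with $e_i(q_i',U)\to0$. Given $R$, Chebyshev's inequality provides numbers $\kappa_i\to0$ such that
\[
\mu^i_P(\{q\in B(\0,R):e_i(q,U)>\kappa_i\})\to0.
\]
On the rest of $P\cap B(\0,R)$, we have just seen that $\tau^i\to\tau$ uniformly. As $\mu_P^i(B(\0,R))$ is bounded, \eqref{directions} follows.
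\end{proof}

\subsection{The span of the tangent directions}
Let $T_0\subset\R^{2n}$ be the span of the lines in $\spt\sigma$.

\begin{lemma}\label{l:span}
We have $\dim T_0\leq2n-k$.
\end{lemma}

\begin{proof}
By \eqref{density}, we can choose $r_i\to0$ so that $\mu^i$ converges to a measure $\nu\neq0$, and
\begin{equation}\label{growth}
\nu(B(\0,R))\lesssim_pR^m,\qquad R>0.
\end{equation}
We may assume that the conclusions of Lemma \ref{l:lines} hold. Fix $\varphi\in C_c^\infty(\He)$, and let
\[
I_i(P):=\int\tau^i(q,U)\nabla_\He\varphi(q)\,d\mu^i_P(q)\in\R^{2n}.
\]
Along a subsequence as in Lemma \ref{l:lines}(b), the limit of $I_i(P)$ is either $0$ or $\int_\ell\tau\nabla_\He\varphi\,d\calH^1$. The latter is also $0$, since the derivative of $\varphi$ along $\ell$ integrates to zero. Hence $I_i(P)\to0$ for almost every $P$, and $\int I_i\,d\eta_{k+1}\to0$ by Lemma \ref{l:lines}(a). Comparing with \eqref{product}, we find that
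\[
\int\tau\zeta\,d\sigma(\tau)=0,\quad\text{where}\quad\zeta:=\int\nabla_\He\varphi\,d\nu.
\]
Taking the inner product with $\zeta$ gives $\int|\tau\zeta|^2\,d\sigma(\tau)=0$, so $\zeta\perp T_0$.

Let $v\in T_0$. Applying this conclusion to the functions $q\mapsto\varphi(q\cdot sv)$, we see that $\int\varphi(q\cdot sv)\,d\nu(q)$ is independent of $s\in\R$. Thus $\nu$ is invariant under right translations by the group generated by $T_0$.

Suppose that $\dim T_0>2n-k$. Then $\dim T_0>n$, so $T_0$ is not isotropic, and it generates the group $T_0\times\R$. Fix $B=B(\0,R_0)$ with $\nu(B)>0$. For $R>R_0$, choose a maximal family of points $g\in(T_0\times\R)\cap B(\0,R)$ such that $\|g'g^{-1}\|>2R_0$ for distinct $g,g'$. Comparing Lebesgue measures in $T_0\times\R$, the family has at least $(R/2R_0)^{\dim T_0+2}$ members. The sets $Bg$ are disjoint, lie in $B(\0,2R)$, and have measure $\nu(B)$. Since $\dim T_0+2>m$, this contradicts \eqref{growth} for large $R$.
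\end{proof}

\subsection{A zero--one law}
A \emph{flag} is a pair $(L,P)$ with $L\subset P$. We equip the space of flags with the $\calG$-invariant measure $d\lambda_P(L)\,d\eta_{k+1}(P)$. The next lemma says that a function of $P$ which is asymptotically a function of $L$ is asymptotically constant.

\begin{lemma}\label{l:zeroOne}
Let $u_i\colon\calA(k)\to\R$ and $v_i\colon\calA(k+1)\to\R$ be Borel functions such that $u_i(L)-v_i(P)\to0$ for almost every flag $(L,P)$. Then there are constants $c_i$ such that $v_i(P)-c_i\to0$ for almost every $P$.
\end{lemma}

\begin{proof}
Let $L_0$ and $P_0$ be the real spans of the first $k$ and $k+1$ standard basis vectors of $\C^n$. The group $\calG$ acts transitively on the flags and on $\calA(k+1)$, and preserves their measures. By Fubini's theorem, a Borel subset of either space is null if and only if its preimage under $g\mapsto(gL_0,gP_0)$, respectively $g\mapsto gP_0$, has Haar measure zero in $\calG$. In particular,
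\begin{equation}\label{lift}
u_i(gL_0)-v_i(gP_0)\to0\quad\text{for almost every }g\in\calG.
\end{equation}
Consider
\[
\calG':=\{h\in\calG:v_i(ghP_0)-v_i(gP_0)\to0\text{ for almost every }g\in\calG\}.
\]
This is a subgroup, because right translations preserve Haar null sets. It clearly contains the stabiliser of $P_0$. By \eqref{lift}, it also contains the stabiliser of $L_0$.

We claim that $\calG'=\calG$. Permutations of the coordinates $1,\ldots,k+1$ of $\C^n$ preserve $P_0$, and permutations of the coordinates $k+1,\ldots,n$ preserve $L_0$. So $\calG'$ contains all permutation matrices. Real rotations in the first two coordinates preserve $P_0$, and multiplication of the last coordinate by a unimodular number preserves $L_0$. By conjugation, $\calG'$ contains all real rotations of coordinate planes, and all diagonal unitary matrices. These generate $U(n)$: use them to make the first column of a given matrix real, then to turn it into the first basis vector, and continue inductively. Finally, $\calG'$ contains the left translations by elements of $L_0$. Conjugating by $U(n)$, it contains the left translations by all $v\in\R^{2n}$, and these generate $\He$. The claim follows.

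By Fubini's theorem, there is now $g_0\in\calG$ such that $v_i(g_0hP_0)-v_i(g_0P_0)\to0$ for almost every $h\in\calG$. Take $c_i:=v_i(g_0P_0)$.
\end{proof}

\subsection{Identifying the blow-ups}
Using Lemma \ref{l:span}, fix a subspace $T\supset T_0$ of dimension $2n-k$. Let $\Pi(q)\in T^\perp$ be the orthogonal projection of $z(q)$. For $a\in T^\perp$, consider the vertical plane
\[
W_a:=\Pi^{-1}\{a\}=(a+T)\times\R,
\]
and set $W_\infty:=\emptyset$. By Lemma \ref{l:trans}, for almost every $P$ the space $U\cap T$ is spanned by a unit vector $b_U$. In this case,
\begin{equation}\label{coords}
q\mapsto(\langle z(q),b_U\rangle,\Pi(q))
\end{equation}
is an affine isomorphism $P\to\R\times T^\perp$. The lines in $P$ with direction contained in $T$ are precisely the sets $P\cap W_a$, $a\in T^\perp$. Define
\[
\nu_a:=\int\calH^1|_{P\cap W_a}\,d\eta_{k+1}(P),\qquad a\in T^\perp\cup\{\infty\}.
\]
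Then $\nu_0$ is a non-zero, left invariant Radon measure on the group $W_0$, and $\nu_a$ is its left translate by $a$. So there is a constant $c_T\in(0,\infty)$ such that $\nu_a$ is $c_T$ times Lebesgue measure on $W_a$, for every $a\in T^\perp$. Of course, $\nu_\infty=0$.

\begin{lemma}\label{l:blowups}
Every sequence $r_i\to0$ has a subsequence along which $\mu^i\to\nu_a$ for some $a\in T^\perp\cup\{\infty\}$.
\end{lemma}

\begin{proof}
We may assume that the conclusions of Lemma \ref{l:lines} hold. Thus, for almost every $P$, every subsequence has a further subsequence along which
\begin{equation}\label{sliceLimit}
E_i\cap P\to P\cap W_a\quad\text{for some }a\in T^\perp\cup\{\infty\}.
\end{equation}
So far, $a$ may depend on $P$ and on the subsequence. We will remove this dependence.

Let $\psi$ be a compactly supported Lipschitz function on $T^\perp$, and set $\psi(\infty)=0$. Fix an even, compactly supported Lipschitz function $\chi$ on $\R$ with integral one. Define, almost everywhere,
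\[
u_i(L):=\sum_{q\in E_i\cap L}\psi(\Pi(q)),\qquad v_i(P):=\int\chi(\langle z(q),b_U\rangle)\,\psi(\Pi(q))\,d\mu^i_P(q).
\]
Suppose that \eqref{sliceLimit} holds along some subsequence. Using the coordinates \eqref{coords}, we see that $v_i(P)\to\psi(a)$. Next, let $\mathcal K$ be a compact family of hyperplanes of $P$ transversal to $b_U$. The sets $L\cap\Pi^{-1}(\spt\psi)$, $L\in\mathcal K$, lie in a fixed ball. Let $\varphi$ be the product of $\psi\circ\Pi$ and a Lipschitz cut-off which equals one on this ball. On $\mathcal K$, we have $N_{E_i\cap P}\varphi=u_i$ and $N_{P\cap W_a}\varphi=\psi(a)$. Hence $u_i\to\psi(a)$ in $L^1(\lambda_P|_{\mathcal K})$.

It follows that, for almost every $P$ and every such $\mathcal K$, we have $u_i-v_i(P)\to0$ in $L^1(\lambda_P|_{\mathcal K})$ along the \emph{whole} sequence. Almost every hyperplane of $P$ is transversal to $b_U$. So, by dominated convergence,
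\[
\iint_{\{L\cap B(\0,R)\neq\emptyset\}}\min\{1,|u_i(L)-v_i(P)|\}\,d\lambda_P(L)\,d\eta_{k+1}(P)\to0,\qquad R\in\N.
\]
After passing to a subsequence, $u_i(L)-v_i(P)\to0$ for almost every flag, and Lemma \ref{l:zeroOne} applies. The constants $c_i$ are bounded, since $v_i(P)$ is bounded for almost every $P$. After passing to another subsequence, there is a number $c(\psi)$ such that $v_i(P)\to c(\psi)$ for almost every $P$.

By a diagonal argument, we can arrange this for a countable family of functions $\psi$ which separates the points of $T^\perp\cup\{\infty\}$. Now, for almost every $P$, every $a$ arising in \eqref{sliceLimit} satisfies $\psi(a)=c(\psi)$ for all these $\psi$. These equations determine $a$. Hence \eqref{sliceLimit} holds along the whole sequence, with the same $a$ for almost every $P$. In particular, $\mu^i_P\to\calH^1|_{P\cap W_a}$. Integrating over $P$, with the help of Lemma \ref{l:lines}(a), we obtain $\mu^i\to\nu_a$.
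\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tangent}]
It remains to show that only $a=0$ occurs in Lemma \ref{l:blowups}. Consider the continuous function
\[
\theta(r):=\int(1-\|q\|)_+\,d\mu_{p,r}(q).
\]
By the formula for the Kor\'anyi norm, $\int(1-\|q\|)_+\,d\nu_a(q)=H(|a|)$, where $H$ is continuous, strictly decreasing on $[0,1]$, and zero on $[1,\infty]$. By scaling,
\begin{equation}\label{scaling}
\mu_{p,r_i}\to\nu_a,\quad s_i\to s\in(0,\infty)\quad\Longrightarrow\quad\theta(s_ir_i)\to H(|a|/s).
\end{equation}
By \eqref{density}, some $a\neq\infty$ occurs. Taking $s$ large, we get $\limsup_{r\to0}\theta(r)=H(0)$.

Suppose that $\theta(\rho_i)\to\theta_*<H(0)$ for some sequence $\rho_i\to0$, and fix $\kappa\in(\theta_*,H(0))$. For large $i$, let $r_i$ be the largest $r<\rho_i$ with $\theta(r)\geq\kappa$. Then $\theta(r_i)=\kappa$, and $\theta<\kappa$ on $(r_i,\rho_i]$. We may assume that $\mu_{p,r_i}\to\nu_a$, and that
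\[
s_i:=\min\{2,\rho_i/r_i\}\to s\in[1,2].
\]
Then $H(|a|)=\kappa$, so $0<|a|<1$. If $s>1$, then \eqref{scaling} gives $\lim\theta(s_ir_i)>\kappa$, although $s_ir_i\in(r_i,\rho_i]$. If $s=1$, it gives $\theta(\rho_i)\to\kappa\neq\theta_*$. Both cases are impossible.

Hence $\theta(r)\to H(0)$ as $r\to0$. This forces $a=0$ in Lemma \ref{l:blowups}, and so $\mu_{p,r}\to\nu_0$.
\end{proof}

\section{A counterexample in codimension $n$}\label{s:example}

In this section, we prove Theorem \ref{mainEx}. Thus $k=n$ and $m=n+2$.

\subsection{Moving a slab without changing its projections}
Let $\W=\{x=0\}$. This subgroup is abelian. We write its points as $w=(y,t)\in\R^n\times\R$, and its group law additively. Let $\mathbf e$ be the first basis vector of $\R^n$. For $a\in\R$, the point \emph{at height $a$ above $w$} is
\[
[w,a]:=w\cdot(a\mathbf e,0,0)=(a\mathbf e,y,t-\tfrac12ay_1).
\]
Write
\[
t_a(w):=t-ay_1\quad\text{and}\quad|w|_a:=\max\{|y_1|,\ldots,|y_n|,|t_a(w)|^{1/2}\}.
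\]
The group law gives $[w,a]^{-1}[w',a]=(0,y'-y,t_a(w'-w))$, and consequently
\begin{equation}\label{metric}
d([w,a],[w',a'])\sim|a-a'|+|w-w'|_a.
\end{equation}

The elements of $G(n)$ transversal to $\{x=0\}$ are the subspaces $V_A=\{(x,Ax):x\in\R^n\}$, where $A$ is a symmetric matrix. They have full measure by Lemma \ref{l:trans}. Let $\pi_A(p)$ be the point where $pV_A$ meets $\W$. Then $\pi^{V_A}=\pi^{V_A}\circ\pi_A$, and the restriction of $\pi^{V_A}$ to $\W$ is a diffeomorphism with constant Jacobian $\det(I+A^2)^{-1/2}$. So it suffices to prove (i) and (ii) of Theorem \ref{mainEx} for the maps $\pi_A$. Multiplying $[w,a]$ on the right by $(-a\mathbf e,-aA\mathbf e,0)$, we find
\begin{equation}\label{projFormula}
\pi_A([w,a])=w-b_A(a),\qquad b_A(a):=(aA\mathbf e,\tfrac12a^2A_{11}).
\end{equation}
The construction rests on the following identity, which holds for \emph{every} $A$:
\begin{equation}\label{key}
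b_A(c+r)-b_A(c-r)=2r(A\mathbf e,cA_{11})\in\ker t_c.
\end{equation}
Thus a slab $\{w:t_c(w)\in I\}$ has the same projections at the heights $c-r$ and $c+r$.

\subsection{The construction}
A \emph{tile} $Q$ of size $r>0$ is specified by a centre $w_Q\in\W$, a height $a_Q\in\R$, and a slope $c_Q\in\{a_Q-r,a_Q+r\}$. As a set, it is the parallelepiped $Q=\{w\in\W:|w-w_Q|_Q\leq r\}$, where
\[
|w|_Q:=\max\{|t_{a_Q}(w)|^{1/2},\ |t_{c_Q}(w)|/r,\ |y_2|,\ldots,|y_n|\}.
\]
Both $|\cdot|_Q$ and $|\cdot|_a$ satisfy the triangle inequality. Since $t_{a_Q}-t_{c_Q}=\pm ry_1$, a $|\cdot|_Q$-ball of radius $\rho$ has measure $2^{n+1}\rho^m$, and
\begin{equation}\label{gauges}
|w|_Q\leq(1+|w|_{a_Q}/r)\,|w|_{a_Q},\qquad|w|_{a_Q}\leq(1+|w|_Q/r)\,|w|_Q.
\end{equation}

Set
\[
\epsilon_j:=\frac{2^{-j}}{100m},\qquad r_0:=1,\qquad r_{j+1}:=\epsilon_j^2r_j.
\]
We define finite families $\calQ_j$ of tiles of size $r_j$, starting from a single tile of size one. The \emph{core} of $Q\in\calQ_j$ is
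\[
Q':=\{w:|w-w_Q|_Q\leq(1-\epsilon_j)r_j\}.
\]
Given $Q\in\calQ_j$, write $a=a_Q$, $r=r_{j+1}$ and $c=a+r$. Divide $\W$ into the slabs
\[
S_l:=\{w:|t_c(w)-2lr^2|\leq r^2\},\qquad l\in\Z.
\]
Put $a_l=a$ for even $l$, and $a_l=a+2r$ for odd $l$. Using a grid in the coordinates $t_{a_l},y_2,\ldots,y_n$, divide $S_l$ into tiles of size $r$, height $a_l$ and slope $c$, with disjoint interiors. The \emph{children} of $Q$ are those of these tiles which meet $Q'$. The family $\calQ_{j+1}$ consists of the children of all the tiles in $\calQ_j$.

Let $R$ be a child of $Q$. Since $t_a=2t_c-t_{a+2r}$, we have $|w-w_R|_a\leq2r$ for $w\in R$, whichever height $R$ has. By \eqref{gauges},
\begin{equation}\label{childDiam}
|w-w'|_Q\leq8r_{j+1},\qquad w,w'\in R.
\end{equation}

Given $A$, the \emph{shadow} of a tile $Q$ is $\widehat Q:=Q-b_A(a_Q)$.

\begin{lemma}\label{l:shadows}
Let $Q\in\calQ_j$ and $\|A\|\leq2^j$. Then the shadows of the children of $Q$ have disjoint interiors, and they lie in the interior of $\widehat Q$.
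\end{lemma}

\begin{proof}
Let $h=b_A(a+2r)-b_A(a)$. After a translation by $b_A(a)$, the shadow of $Q$ becomes $Q$. The shadow of a child $R$ becomes $R$ if its slab is even, and $R-h$ if its slab is odd. By \eqref{key}, translation by $h$ preserves every slab, so the interiors remain disjoint.

By \eqref{key} again, $t_a(h)=2r^2A_{11}$ and $|h|_a\leq2^{j+1}r$. Hence $|h|_Q\leq2^{j+2}r$. By \eqref{childDiam}, all the points of $R$ and $R-h$ are within $|\cdot|_Q$-distance $(8+2^{j+2})r_{j+1}<\epsilon_jr_j$ of $Q'$. So they are interior points of $Q$.
\end{proof}

With $A=0$, the lemma shows that the tiles in $\calQ_j$ have disjoint interiors, and that children lie in the interior of their parent. Let
\[
K:=\bigcap_{j\geq0}\bigcup_{Q\in\calQ_j}Q,\qquad K_Q:=K\cap Q.
\]
Each $w\in K$ lies in exactly one tile $Q_j(w)\in\calQ_j$, and is an interior point of that tile. Since the children of a tile cover its core,
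\begin{equation}\label{KQ}
|K_Q|\geq|Q|\prod_{i\geq j}(1-\epsilon_i)^m\geq(1-2^{-j-1})|Q|,\qquad Q\in\calQ_j.
\end{equation}
The heights $a_{Q_j(w)}$ converge uniformly to a continuous function $\phi\colon K\to\R$, and
\begin{equation}\label{phi}
0\leq\phi(w)-a_Q\leq3r_{j+1},\qquad w\in K_Q,\ Q\in\calQ_j.
\end{equation}
Our set is the intrinsic graph
\[
E:=\Phi(K),\qquad\Phi(w):=[w,\phi(w)].
\]
It is compact. From now on, $\mu$ denotes the image under $\Phi$ of Lebesgue measure on $K$.

\subsection{Properties of the set}
Theorem \ref{mainEx} follows from the next three lemmas.

\begin{lemma}\label{l:regular}
We have $\mu(B(p,\rho))\sim\rho^m$ for $p\in E$ and $0<\rho\leq1$. Consequently, $\mu\sim\calH^m|_E$, and $E$ is $m$-Ahlfors--David regular.
\end{lemma}

\begin{proof}
Since $\pi_0\circ\Phi$ is the identity, $\mu(B(p,\rho))\leq|\pi_0(B(p,\rho))|\lesssim\rho^m$ by \eqref{ballProj}.

For the lower bound, let $p=\Phi(w)$, $r_{j+1}\leq\rho\leq r_j$, and $Q=Q_j(w)$. By \eqref{childDiam}, there is $w'\in Q'$ with $|w-w'|_Q\leq8\rho$. Consider
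\[
Z:=\{v\in Q':|v-w'|_Q\leq\rho/2\}.
\]
In the coordinates defining $|\cdot|_Q$, this is the intersection of two boxes, and it contains at least half of each side of the smaller one. So $|Z|\geq(\rho/2)^m$. The children $R$ of $Q$ which meet $Z$ cover it. By \eqref{KQ}, the corresponding sets $K_R$ have total measure at least $|Z|/2$. Their points $v$ satisfy $|v-w|_Q\leq17\rho$, so $d(\Phi(v),p)\lesssim\rho$ by \eqref{metric}, \eqref{gauges} and \eqref{phi}. Thus $\mu(B(p,C\rho))\gtrsim\rho^m$ for a constant $C=C(n)$, which suffices.
\end{proof}

\begin{lemma}\label{l:projections}
Let $Q\in\calQ_j$ and $\|A\|\leq2^j$. Then $\Psi:=\pi_A\circ\Phi$ is injective on $K_Q$, and $|\Psi(F)|=|F|$ for all Borel sets $F\subset K_Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:shadows}, the shadows of the descendants of $Q$ are nested in the same way as the tiles. Within each generation they have disjoint interiors, and their Euclidean diameters tend to zero. For $w\in K_Q$, formula \eqref{projFormula} shows that $\Psi(w)$ is the limit of the points $w-b_A(a_{Q_i(w)})$. So $\Psi(w)$ is the common point of the shadows of $Q_i(w)$, $i\geq j$, and it is an interior point of each. This proves injectivity.

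Let $R$ be $Q$ or one of its descendants. The same description shows that $\Psi(K_R)$ is the decreasing intersection, over $i$, of the unions of the shadows of the descendants of $R$ in $\calQ_i$. Shadows are translates of tiles, so $|\Psi(K_R)|=|K_R|$. Any two sets $K_R$ are nested or disjoint, and these sets generate the Borel subsets of $K_Q$. Hence the measures $F\mapsto|\Psi(F)|$ and $F\mapsto|F|$ coincide.
\end{proof}

With $j=0$, Lemmas \ref{l:regular} and \ref{l:projections} give Theorem \ref{mainEx}(ii) for the open set $\{V_A:\|A\|<1\}$. For arbitrary $A$, choose $j$ with $\|A\|\leq2^j$. Then
\[
\mu(F)/\#\calQ_j\leq|\pi_A(F)|\leq\mu(F)
\]
for Borel sets $F\subset E$, which gives (i).

\begin{lemma}
The set $E$ is purely unrectifiable in codimension $n$.
\end{lemma}

\begin{proof}
Suppose that $\mu(S)>0$ for an $\He$-regular surface $S$ of codimension $n$. Let $p=\Phi(w)\in S$ be a $\mu$-density point of $S$. By Lemma \ref{l:regular}, $\dist(q,S)=o(d(p,q))$ as $q\to p$ in $E$. So, if $f$ defines $S$ near $p$, then \eqref{taylor} gives
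\[
\nabla_\He f(p)\,(z(q)-z(p))=o(d(p,q))\quad\text{as }q\to p\text{ in }E.
\]
The kernel of $\nabla_\He f(p)$ has dimension $n$, so it does not contain $\R\mathbf e\times\R^n$. Hence there is a non-zero pair $(\alpha,\xi)\in\R\times\R^n$ such that
\begin{equation}\label{flat}
\alpha(\phi(v)-\phi(w))+\langle\xi,y(v)-y(w)\rangle=o(d(\Phi(v),p))\quad\text{as }v\to w\text{ in }K.
\end{equation}

Let $j\to\infty$, and write $Q=Q_j(w)$, $R=Q_{j+1}(w)$, $a=a_Q$ and $r=r_{j+1}$. For $v\in K_R$, we have $|v-w|_{a_R}\leq4r$, $|\phi(v)-\phi(w)|=o(r)$ and $d(\Phi(v),p)\lesssim r$. So \eqref{flat} gives $\langle\xi,y(v)-y(w)\rangle=o(r)$ on $K_R$. If $\xi\neq0$, it follows that $|K_R|=o(r^m)$, contradicting \eqref{KQ}. Hence $\xi=0$.

Next, pick $w'\in R\cap Q'$, and let $h=3r(\mathbf e,a)\in\W$. Among the coordinates defining $|\cdot|_Q$, translation by $h$ changes only $t_{c_Q}/r_j$, and by the amount $3r$. So one of the two segments from $w'$ to $w'\pm h$ lies in $Q'$. Along this segment, $t_{a+r}$ changes by $3r^2$, which exceeds the width $2r^2$ of a slab. Therefore the segment meets children of $Q$ of both heights. Choose one whose height differs from $a_R$, and a point $v\in K$ in it. Then $d(\Phi(v),p)\lesssim r$, while $|\phi(v)-\phi(w)|\geq r$ by \eqref{phi}. Now \eqref{flat} gives $\alpha=0$, a contradiction.
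\end{proof}

\section{Removability, and unboundedness of the Riesz transform}\label{s:rem}

In this section, $n=1$, and we keep the notation of Section \ref{s:example}. The \emph{sub-Laplacian} is $\Delta_\He=X^2+Y^2$, where $X=\partial_x-\frac y2\partial_t$ and $Y=\partial_y+\frac x2\partial_t$. A compact set $F\subset\He$ is \emph{removable for Lipschitz harmonic functions} if the following holds for all open sets $\Omega\supset F$: a Lipschitz function $u\colon\Omega\to\R$ with $\Delta_\He u=0$ in $\Omega\setminus F$ satisfies $\Delta_\He u=0$ in $\Omega$. Here is the precise form of Theorem \ref{mainRem}.

\begin{thm}\label{mainRem2}
Every compact subset $F$ of the set $E\subset\He^1$ constructed in Section \ref{s:example} is removable for Lipschitz harmonic functions.
\end{thm}

\begin{proof}
Let $u$ be as in the definition. A Lipschitz function which is harmonic off a compact set of finite $\calH^3$ measure is, near that set, the sum of a harmonic function and the potential of a measure with bounded density with respect to $\calH^3$ on the set \cite[Theorem 3.12]{CM}. By Lemma \ref{l:regular}, it follows that $\Delta_\He u=f\mu$ in $\Omega$, where $f\in L^\infty(\mu)$ vanishes outside $F$. Suppose that $f\neq0$, and let $p=\Phi(w)\in F$ be a Lebesgue point of $f$ with $f(p)\neq0$. We may assume that $f(p)=1$. We will reach a contradiction by blowing up at the edges of the tiles containing $w$.

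Write $Q=Q_j(w)$, $R=Q_{j+1}(w)$ and $r=r_{j+1}$. The point $w_j:=w_R+(r,ra_R)$ is the midpoint of one of the two sides of $R$ which lie on the boundary of its slab. Let $p_j:=[w_j,a_R]$, so that $d(p,p_j)\lesssim r$. We claim that, for a small absolute constant $\kappa>0$,
\begin{equation}\label{isolated}
E\cap B(p_j,\kappa r)\subset\Phi(K_R).
\end{equation}
Indeed, if $\Phi(v)\in B(p_j,\kappa r)$, then \eqref{metric} gives
\[
|v-w_j|_{a_R}+|\phi(v)-a_R|\lesssim\kappa r.
\]
For small $\kappa$, this implies that $|v-w_j|_Q\leq r$, and so $v\in Q$ by \eqref{childDiam}. It also implies that $|v-w_j|_R\leq r/2$, so $v$ lies either in $R$ or in the interior of the adjacent slab. In the second case, $v$ lies in a child of $Q$ of the other height. Then $|\phi(v)-a_R|\geq r$, which is impossible for small $\kappa$. This proves \eqref{isolated}.

The map $v\mapsto\delta_{1/r}(p_j^{-1}[v,a_R])$ has Jacobian $r^{-3}$, and it sends $R$ to one of the two parallelograms
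\[
\Theta_\pm=\{(0,y,t):|t|\leq1,\ |y+1\pm t|\leq1\}.
\]
Pass to a subsequence along which the sign is constant. By \eqref{KQ}, \eqref{phi}, \eqref{isolated} and the choice of $p$, the measures $(f\mu)_{p_j,r}$ converge to Lebesgue measure on $\Theta_\pm$ in the interior of $B(\0,\kappa)$. These measures are the sub-Laplacians of the uniformly Lipschitz functions
\[
q\mapsto r^{-1}\big(u(p_j\delta_r(q))-u(p_j)\big).
\]
By the Arzel\`a--Ascoli theorem, there is a Lipschitz function near $\0$ whose sub-Laplacian is Lebesgue measure on $\{x=0,\ y\pm t\leq0\}$. We blow up once more, at $\0$. Since $\delta_{1/\rho}$ maps this half-plane to $\{x=0,\ y\pm\rho t\leq0\}$, we obtain a Lipschitz function $g\colon\He\to\R$ such that $\Delta_\He g$ is Lebesgue measure on $\{x=0,\ y\leq0\}$.

The averages
\[
g_N(z,t):=\frac1N\int_0^N\big(g(z,t+s)-g(0,s)\big)\,ds
\]
are uniformly Lipschitz, vanish at $\0$, and have the same sub-Laplacian as $g$. Since $|g(z,t+N)-g(z,t)|\lesssim_g\sqrt N$, we have $|g_N(z,t)-g_N(z,0)|\lesssim_g|t|/\sqrt N$. So a subsequence converges to a function independent of $t$. This is a Euclidean Lipschitz function on $\R^2$ whose Laplacian is length measure on the ray $\{x=0,\ y\leq0\}$. Near the origin, it differs by a harmonic function from the logarithmic potential of the segment $\{0\}\times[-1,0]$. But the $y$-derivative of this potential at $(0,y)$, $y>0$, equals $\frac1{2\pi}\log(1+1/y)$, which is unbounded.

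This contradiction shows that $f=0$, so $\Delta_\He u=0$ in $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corRiesz}]
The Heisenberg Riesz transform is the singular integral with kernel $\nabla_\He\|\cdot\|^{-2}$, and its boundedness on $L^2(\nu)$ means uniform boundedness of its truncations. By \cite[Theorem 1.2]{CFO2}, if this holds for a non-zero measure $\nu$ with $\nu(B(p,r))\leq Cr^3$ whose support has locally finite $\calH^3$ measure, then $\spt\nu$ is not removable. For $\spt\nu\subset E$, this is ruled out by Theorem \ref{mainRem2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDFMT} Z. M. Balogh, E. Durand-Cartagena, K. F\"assler, P. Mattila and J. T. Tyson, \emph{The effect of projections on dimension in the Heisenberg group}, Rev. Mat. Iberoam. 29 (2013), 381--432.

\bibitem{BFMT} Z. M. Balogh, K. F\"assler, P. Mattila and J. T. Tyson, \emph{Projection and slicing theorems in Heisenberg groups}, Adv. Math. 231 (2012), 569--604.

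\bibitem{Be} A. S. Besicovitch, \emph{On the fundamental geometrical properties of linearly measurable plane sets of points (III)}, Math. Ann. 116 (1939), 349--357.

\bibitem{CFO1} V. Chousionis, K. F\"assler and T. Orponen, \emph{Intrinsic Lipschitz graphs and vertical $\beta$-numbers in the Heisenberg group}, Amer. J. Math. 141 (2019), 1087--1147.

\bibitem{CFO2} V. Chousionis, K. F\"assler and T. Orponen, \emph{Boundedness of singular integrals on $C^{1,\alpha}$ intrinsic graphs in the Heisenberg group}, Adv. Math. 354 (2019), 106745; arXiv:1708.08444.

\bibitem{CLY} V. Chousionis, S. Li and R. Young, \emph{The Riesz transform on intrinsic Lipschitz graphs in the Heisenberg group}, arXiv:2207.03013.

\bibitem{CM} V. Chousionis and P. Mattila, \emph{Singular integrals on self-similar sets and removability for Lipschitz harmonic functions in Heisenberg groups}, J. Reine Angew. Math. 691 (2014), 29--60.

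\bibitem{DM} G. David and P. Mattila, \emph{Removable sets for Lipschitz harmonic functions in the plane}, Rev. Mat. Iberoam. 16 (2000), 137--215.

\bibitem{DMMPR} G. De Philippis, A. Marchese, A. Merlo, A. Pinamonti and F. Rindler, \emph{On the converse of Pansu's theorem}, arXiv:2211.06081.

\bibitem{FO} K. F\"assler and T. Orponen, \emph{Vertical projections in the Heisenberg group via cinematic functions and point-plate incidences}, Adv. Math. 431 (2023), 109248.

\bibitem{FOR} K. F\"assler, T. Orponen and S. Rigot, \emph{Semmes surfaces and intrinsic Lipschitz graphs in the Heisenberg group}, Trans. Amer. Math. Soc. 373 (2020), 5957--5996.

\bibitem{Fe47} H. Federer, \emph{The $(\varphi,k)$ rectifiable subsets of $n$ space}, Trans. Amer. Math. Soc. 62 (1947), 114--192.

\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FSSC01} B. Franchi, R. Serapioni and F. Serra Cassano, \emph{Rectifiability and perimeter in the Heisenberg group}, Math. Ann. 321 (2001), 479--531.

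\bibitem{FSSC07} B. Franchi, R. Serapioni and F. Serra Cassano, \emph{Regular submanifolds, graphs and area formula in Heisenberg groups}, Adv. Math. 211 (2007), 152--203.

\bibitem{Ho} R. Hovila, \emph{Transversality of isotropic projections, unrectifiability, and Heisenberg groups}, Rev. Mat. Iberoam. 30 (2014), 463--476.

\bibitem{JN} A. Julia and S. Nicolussi Golo, \emph{Intrinsic rectifiability via flat cones in the Heisenberg group}, arXiv:2003.09196.

\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{MaS} P. Mattila, \emph{Rectifiability: a survey}, Cambridge University Press, 2023; arXiv:2112.00540.

\bibitem{MSS} P. Mattila, R. Serapioni and F. Serra Cassano, \emph{Characterizations of intrinsic rectifiability in Heisenberg groups}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 9 (2010), 687--723.

\bibitem{NTV} F. Nazarov, X. Tolsa and A. Volberg, \emph{The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions}, Publ. Mat. 58 (2014), 517--532.

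\bibitem{Or} T. Orponen, \emph{Plenty of big projections imply big pieces of Lipschitz graphs}, Invent. Math. 226 (2021), 653--709.

\bibitem{St} R. S. Strichartz, \emph{$L^p$ harmonic analysis and Radon transforms on the Heisenberg group}, J. Funct. Anal. 96 (1991), 350--406.

\bibitem{Vi} D. Vittone, \emph{Lipschitz graphs and currents in Heisenberg groups}, Forum Math. Sigma 10 (2022), e6; arXiv:2007.14286.

\bibitem{Wh} B. White, \emph{A new proof of Federer's structure theorem for $k$-dimensional subsets of $\R^N$}, J. Amer. Math. Soc. 11 (1998), 693--701.

\end{thebibliography}

\end{document}
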